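\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Covariance, susceptibility and the area law for FKG states\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the entanglement entropy of any nonnegative wave function satisfying the FKG lattice condition by its two-point function. The inequality involves no geometry and is sharp up to a constant. It follows that, for such states on $\Z^d$, decay of the two-point function like $|x|^{-a}$ with $a>d+1$ implies the area law, for regions of every shape and without logarithmic correction. This answers the question of Brand\~ao and Horodecki for FKG states, and proves the area law conjecture for gapped ferromagnetic Hamiltonians in a transverse field, in every dimension. A second inequality, in terms of the susceptibility, covers positive temperatures and long-range interactions. After averaging over the longitudinal field, it gives an area law up to a logarithm with no assumption on gaps or correlations.
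\end{abstract}

\section{Introduction and main results}\label{sec:int}

Let $V$ be a finite set and $\Omega_V=\{0,1\}^V$. A pure state of the spins in $V$ is a unit vector $\psi\in\ell^2(\Omega_V)$. The entanglement entropy of $A\subset V$ is
\[
S_\psi(A)=-\tr(\rho_A\log\rho_A),\qquad \rho_A=\tr_{V\setminus A}|\psi\rangle\langle\psi| .
\]
When $V$ is a box of $\Z^d$, we denote by $\partial A$ the set of nearest-neighbor edges joining $A$ to $V\setminus A$. A family of states obeys the \emph{area law} if $S_\psi(A)\le C|\partial A|$ with $C$ independent of $A$ and $V$; see \cite{ECP10} for a survey.

The area law conjecture asserts this bound for unique gapped ground states of local Hamiltonians. Hastings \cite{Has07} proved it for $d=1$. For $d=2$, Anshu et al.\ \cite{AAG22} treated locally gapped frustration-free systems, and a proof of the general case appears in the recent preprint \cite{OAI26}. For $d\geq3$ the results that we know of need further input, such as a gapped path to a state known to obey the area law \cite{VMV13}, or bounds on the low-energy density of states \cite{Mas09,BC15,GA26}. Brand\~ao and Horodecki \cite{BH15} showed that, for $d=1$, exponential decay of the correlations between arbitrary regions is already sufficient. They asked whether the same holds in higher dimensions.

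Our goal is to solve both problems, in every dimension, for the following class of states. We call $\psi$ an \emph{FKG state} if $\psi\ge0$ and
\begin{equation}\label{FKG}
\psi(\sigma\vee\tau)\,\psi(\sigma\wedge\tau)\ge\psi(\sigma)\,\psi(\tau)\qquad\text{for all }\sigma,\tau\in\Omega_V .
\end{equation}
Equivalently, the probability measure $\psi^2$ satisfies the lattice condition of Fortuin, Kasteleyn and Ginibre \cite{FKG71}. We write $\Cov_\psi$ for covariance under $\psi^2$, and set
\[
\eta(t)=t\Big(1+\log\frac1t\Big)\quad\text{for }0\le t\le1,\qquad \eta(t)=1\quad\text{for }t\ge1 .
\]

\begin{theorem}\label{th:cov}
For every FKG state $\psi$ and every $A\subset V$,
\begin{equation}\label{eq:cov}
S_\psi(A)\le10\sum_{x\in A}\eta\bigg(\sum_{y\in V\setminus A}\Cov_\psi(\sigma_x,\sigma_y)\bigg).
\end{equation}
\end{theorem}

This is a counterpart for entanglement of Newman's inequality \cite{New80}, by which covariances control the dependence between associated random variables. Bounds of a similar kind are known for quasi-free states \cite{CEPD06,ECP10}. Inequality \eqref{eq:cov} is sharp up to the constant, and it fails for general nonnegative states; see Remark \ref{rem:sharp}.

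\begin{theorem}\label{th:area}
Let $V$ be a box of $\Z^d$, $d\ge1$, and let $\psi$ be an FKG state.
\begin{enumerate}
\item[(i)] If $\Cov_\psi(\sigma_x,\sigma_y)\le\theta(y-x)$ for all $x\ne y$, then for every $A\subset V$,
\begin{equation}\label{eq:area}
S_\psi(A)\le10\,|\partial A|\sum_{z\ne0}|z|_1\,\eta(\theta(z)).
\end{equation}
In particular, the area law holds when $\theta(z)=K|z|_1^{-a}$ with $a>d+1$.
\item[(ii)] Let $u(r)=\max_x\sum_{y:\,|y-x|_\infty\ge r}\Cov_\psi(\sigma_x,\sigma_y)$. For every cube $Q\subset\Z^d$ with $L^d$ sites,
\begin{equation}\label{eq:cube}
S_\psi(V\cap Q)\le20\,d\,L^{d-1}\sum_{r\geq1}\eta(u(r)).
\end{equation}
\item[(iii)] Conversely, let $v:\{1,2,\dots\}\to[0,\frac12]$ be nonincreasing with $\sum_r\eta(v(r))=\infty$. Then there are FKG states on boxes, all with $u\le v$, and cubes $Q$ with $L^d$ sites, such that $L^{1-d}S_\psi(V\cap Q)\to\infty$.
\end{enumerate}
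\end{theorem}

The function $u$ is the Cox--Grimmett coefficient \cite{CG84}. Parts (ii) and (iii) identify $\sum_r\eta(u(r))<\infty$ as the exact condition on it that guarantees the area law for cubes.

Probabilistic bounds on entanglement go back to Grimmett et al.\ \cite{GOS08,GOS20}, who studied the quantum Ising chain in a strong transverse field. The work closest to ours is that of Aizenman and Warzel \cite{AW24}. They proved area-law type bounds in all dimensions for states that decorrelate rapidly after conditioning on the spins in a buffer, and used the FKG property to verify this hypothesis for the subcritical quantum Ising model. Yang et al.\ \cite{YSBP24} also related conditional independence to the area law for nonnegative states. That approach approximates $\psi$ by a state of low Schmidt rank. The buffer has to be wide enough to make the total error small, and this costs a logarithm of the size of $A$. Theorem \ref{th:area} has no such factor, needs only polynomial decay, and involves only the unconditioned two-point function.

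We turn to Hamiltonians. Let $n_x$ be multiplication by $\sigma_x$, and let $X_x$ be the operator that flips the spin at $x$. A function $W:\Omega_V\to\R$ is \emph{submodular} if $\e^{-W}$ satisfies \eqref{FKG}. Viewing $W$ as a diagonal operator, we consider
\begin{equation}\label{H}
H=W-\sum_{x\in V}h_xX_x,\qquad W\text{ submodular},\quad h_x>0 .
\end{equation}
The ground state $\psi_0$ of $H$ is unique and is an FKG state (Lemma \ref{lem:path}). The main example is
\begin{equation}\label{pair}
W=-\sum_{\{x,y\}}J_{xy}n_xn_y-\sum_xg_xn_x,\qquad J_{xy}\ge0,\quad g_x\in\R,
\end{equation}
which is the ferromagnetic quantum Ising model with arbitrary longitudinal fields. After exchanging $0$ and $1$ on one sublattice, it is also the Rydberg Hamiltonian with nearest-neighbor repulsion on a bipartite graph. Many-body terms $-J_Y\prod_{x\in Y}n_x$ with $J_Y\geq0$ are allowed in \eqref{H} as well.

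\begin{theorem}\label{th:gap}
Let $V$ be a box of $\Z^d$, $d\geq1$, and let $H$ be as in \eqref{H}. Assume that $h_x\le K$ and $W=\sum_YW_Y$, where $Y$ runs over the subsets of $V$ of diameter at most $R$, the function $W_Y$ depends only on the spins in $Y$, and $|W_Y|\le K$. If the spectral gap of $H$ is at least $\Delta>0$, then
\[
S_{\psi_0}(A)\le C(d,R,K,\Delta)\,|\partial A|\qquad\text{for every }A\subset V .
\]
\end{theorem}

No translation invariance is assumed, and no gap other than that of $H$ itself. In the next result the hypotheses of Theorem \ref{th:area} are verified directly. Write $Z_x=2n_x-1$, and let $h_c(d)$ be the zero-temperature critical field of the Hamiltonian $-\sum_{x\sim y}Z_xZ_y-h\sum_xX_x$ on $\Z^d$.

\begin{corollary}\label{cor:RFIM}
Let $h>h_c(d)$. On a box of $\Z^d$, consider
\[
H=-\sum_{x\sim y}J_{xy}Z_xZ_y-\sum_xh_xX_x-\sum_xg_xZ_x,\qquad 0\le J_{xy}\le1,\quad h_x\ge h,\quad g_x\in\R .
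\]
Then $S_{\psi_0}(A)\le C(d,h)\,|\partial A|$ for every $A$.
\end{corollary}

For pair interactions there is a second inequality, which holds at every temperature. For $\beta<\infty$ let $\varrho_\beta=\e^{-\beta H}/\tr\e^{-\beta H}$. Its canonical purification is the state $\psi_\beta(\sigma,\tau)=\varrho_\beta^{1/2}(\sigma,\tau)$ on two copies of $V$. Let $R_\beta(A)$ be the entanglement entropy in $\psi_\beta$ of the union of the two copies of $A$. This \emph{reflected entropy} is an upper bound for the mutual information between $A$ and $V\setminus A$ in $\varrho_\beta$; see \cite{DF21}. We put $R_\infty(A)=2S_{\psi_0}(A)$. For $\beta\in(0,\infty]$, let $\langle\cdot\rangle_\beta$ denote the thermal or ground state expectation, and define
\[
\chi_\beta(x,y)=\frac{\partial\langle n_x\rangle_\beta}{\partial g_y},\qquad J_A(y)=\sum_{z\in V\setminus A}J_{yz},\qquad J(\partial A)=\sum_{y\in A}J_A(y).
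\]

\begin{theorem}\label{th:sus}
Let $H$ be given by \eqref{H} and \eqref{pair}, on any finite set $V$. For every $\beta\in(0,\infty]$ and $A\subset V$,
\begin{equation}\label{eq:sus}
R_\beta(A)\le20\sum_{x\in A}\eta\bigg(\sum_{y\in A}\chi_\beta(x,y)J_A(y)\bigg).
\end{equation}
\end{theorem}

In contrast with the general thermal area law of Wolf et al.\ \cite{WVHC08}, there is no factor of $\beta$ in \eqref{eq:sus}. To state its consequences, we define for nonempty $A$
\[
\Lambda_A(m)=|A|\,\eta\big(m/|A|\big)\le m\Big(1+\log_+\frac{|A|}{m}\Big).
\]

\begin{corollary}\label{cor:sus}
In the setting of Theorem \ref{th:sus}, the following hold.
\begin{enumerate}
\item[(i)] If $\sum_x\chi_\beta(x,y)\le\bar\chi$ for all $y$, then $R_\beta(A)\le20\,\Lambda_A\big(\bar\chi\,J(\partial A)\big)$.
\item[(ii)] Suppose that $H$ is invariant under a transitive group of permutations of $V$, so that $h_x\equiv h$, and that its spectral gap is at least $\Delta>0$. Then $S_{\psi_0}(A)\le10\,\Lambda_A\big(h\,J(\partial A)/\Delta^2\big)$.
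\item[(iii)] Let $R_{\beta,\lambda}(A)$ refer to the Hamiltonian $H-\lambda\sum_xn_x$. For every interval $I$ of length $\ell\in(0,\infty)$,
\[
\frac1\ell\int_IR_{\beta,\lambda}(A)\,\d\lambda\le20\,\Lambda_A\big(J(\partial A)/\ell\big).
\]
\end{enumerate}
\end{corollary}

For a cube of side $L$ and couplings $J_{xy}\le K|x-y|_1^{-\alpha}$ with $\alpha>d+1$, we have $J(\partial A)=O(L^{d-1})$, and each of the three bounds is $O(L^{d-1}\log L)$. Part (ii) holds on arbitrary transitive graphs, a setting in which one cannot rely on Euclidean geometry; for general Hamiltonians on general graphs the area law is false \cite{AHL14}. Part (iii) makes no assumption on the gap or on correlations.

Our results leave the two problems open outside the FKG class. They also do not give an area law at a given critical point, where the sums in \eqref{eq:cov} and \eqref{eq:sus} are expected to diverge.

The proofs rest on one idea. We sample the spins of $A$ one at a time from independent uniform variables. This embeds $\ell^2(\Omega_A)$ isometrically in a new tensor product, with one factor for each uniform variable. By monotonicity, each factor is pure up to an error bounded by a covariance, and subadditivity of the entropy in the new factors gives the result.

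Section \ref{sec:pre} collects the standard tools. The embedding is carried out in Section \ref{sec:coding}. Section \ref{sec:area} contains the proofs of Theorems \ref{th:cov}--\ref{th:gap} and Corollary \ref{cor:RFIM}, and Section \ref{sec:sus} those of Theorem \ref{th:sus} and Corollary \ref{cor:sus}. An elementary entropy estimate is deferred to the appendix.

Throughout, logarithms are natural, $\log_+=\max(\log,0)$, configurations are ordered coordinatewise, and $\|\mu-\mu'\|_\TV=\frac12\sum_b|\mu(b)-\mu'(b)|$. We write $B=V\setminus A$.

\section{Preliminaries}\label{sec:pre}

The function $\eta$ is continuous, concave and nondecreasing, with $\eta(0)=0$. Consequently,
\begin{equation}\label{eta}
\eta(s+t)\le\eta(s)+\eta(t)\qquad\text{for all }s,t\ge0 .
\end{equation}

We call a nonnegative function on $\Omega_V$ \emph{log-supermodular} if it satisfies \eqref{FKG}. We need three classical facts; see \cite{FKG71,KR80} and \cite[Chapter 2]{Gri06}.
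\begin{enumerate}
\item[(F1)] Log-supermodularity is preserved by products, positive powers, pointwise limits, fixing some coordinates, and summing over some coordinates.
\item[(F2)] Let $\mu$ be a strictly positive log-supermodular probability measure on $\Omega_A\times\Omega_B$. Then nondecreasing functions have nonnegative covariance. Moreover, if $a\ge a'$ in $\Omega_A$, there is a coupling $(b,b')$ of $\mu(\cdot\mid a)$ and $\mu(\cdot\mid a')$ with $b\ge b'$.
\item[(F3)] Bounded nondecreasing functions of independent real random variables have nonnegative covariance (Harris's inequality).
\end{enumerate}
We also use two properties of the entropy $S(\rho)=-\tr(\rho\log\rho)$ on separable Hilbert spaces; see \cite{Weh78}.
\begin{enumerate}
\item[(E1)] If $\rho$ is a density operator on a finite tensor product, with marginals $\rho_1,\dots,\rho_n$, then $S(\rho)\le\sum_kS(\rho_k)$.
\item[(E2)] If $(f_m)$ is an orthonormal basis and $q_m=\langle f_m,\rho f_m\rangle$, then $S(\rho)\le-\sum_mq_m\log q_m$.
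\end{enumerate}

The next construction is the sequential transform of Rosenblatt \cite{Ros52}. Its monotonicity for FKG measures is well known, and is exploited for instance in \cite{DRT19}. Let $\nu$ be a strictly positive log-supermodular probability measure on $\{0,1\}^n$, and let
\[
p_k(a_1,\dots,a_{k-1})=\nu(a_k=1\mid a_1,\dots,a_{k-1}).
\]
Define $\Phi=(\Phi_1,\dots,\Phi_n):[0,1]^n\to\{0,1\}^n$ recursively by
\begin{equation}\label{Phi}
\Phi_k(u)=\mathbf 1\big\{u_k>1-p_k(\Phi_1(u),\dots,\Phi_{k-1}(u))\big\}.
\end{equation}

\begin{lemma}\label{lem:Phi}
The map $\Phi$ is nondecreasing and sends Lebesgue measure to $\nu$.
\end{lemma}
\begin{proof}
Given $u_1,\dots,u_{k-1}$, the probability that $\Phi_k=1$ is $p_k(\Phi_1,\dots,\Phi_{k-1})$, so $\Phi$ has law $\nu$. Each $p_k$ is nondecreasing by (F1) and (F2). By induction on $k$, so is each $\Phi_k$.
\end{proof}

Finally we recall the discrete path integral for \eqref{H}. Fix $\beta<\infty$ and an even integer $N\ge4$, and put
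\[
\delta=\beta/N,\qquad M_\delta=\exp\Big(\delta\sum_xh_xX_x\Big),\qquad T=\e^{-\delta W/2}M_\delta\,\e^{-\delta W/2}.
\]
The entry $M_\delta(\sigma,\tau)$ is a product over $x$ of factors equal to $\cosh(\delta h_x)$ if $\sigma_x=\tau_x$ and to $\sinh(\delta h_x)$ otherwise. On paths $(\sigma^t)_{t\in\Z/N\Z}$ with values in $\Omega_V$, define the probability measure
\begin{equation}\label{path}
\P_N\big((\sigma^t)_t\big)=\frac1{\tr T^N}\prod_t\e^{-\delta W(\sigma^t)}M_\delta(\sigma^t,\sigma^{t+1}).
\end{equation}
Let $\mu_N$ be the law of $(\sigma^0,\sigma^{N/2})$ under $\P_N$.

\begin{lemma}\label{lem:path}
The measure $\P_N$ is strictly positive and log-supermodular. The ground state $\psi_0$ of $H$ is unique and can be chosen strictly positive. Furthermore,
\begin{equation}\label{limits}
\lim_{N\to\infty}\sqrt{\mu_N}=\psi_\beta,\qquad\lim_{\beta\to\infty}\psi_\beta=\psi_0\otimes\psi_0,
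\end{equation}
and $\psi_0$ is an FKG state.
\end{lemma}
\begin{proof}
Since $\cosh\ge\sinh>0$ on $(0,\infty)$, every factor in \eqref{path} is positive and log-supermodular. The matrix $H$ is irreducible with nonpositive off-diagonal entries, so the second assertion is the Perron--Frobenius theorem. As $T$ is symmetric, $\mu_N(\sigma,\tau)=T^{N/2}(\sigma,\tau)^2/\tr T^N$. The Lie--Trotter formula now gives the first limit in \eqref{limits}, and uniqueness of the ground state gives the second. By (F1), $\psi_0\otimes\psi_0$ is log-supermodular, and hence so is $\psi_0$.
\end{proof}

\section{Monotone coding}\label{sec:coding}

Both main inequalities will be deduced from the following proposition.

\begin{proposition}\label{prop:key}
Let $\mu$ be a strictly positive probability measure on $\Omega_A\times\Omega_B$ whose marginal $\nu$ on $\Omega_A$ is log-supermodular. Suppose that $G:\Omega_A\to\R$ satisfies
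\begin{equation}\label{G}
\|\mu(\cdot\mid a)-\mu(\cdot\mid a')\|_\TV\le G(a)-G(a')\qquad\text{whenever }a\ge a'.
\end{equation}
Then
\[
S_{\sqrt\mu}(A)\le10\sum_{x\in A}\eta\big(\Cov_\nu(a_x,G(a))\big).
\]
\end{proposition}

\begin{proof}
Identify $A$ with $\{1,\dots,n\}$, and let $\Phi$ be the map \eqref{Phi} for $\nu$.

\smallskip
\textbf{Step 1}. We first change the tensor product structure on the side of $A$. For $a\in\Omega_A$ let $\varphi_a=\sqrt{\mu(\cdot\mid a)}$, a unit vector of $\ell^2(\Omega_B)$. If $(e_a)$ is the standard basis of $\ell^2(\Omega_A)$, then
\[
\sqrt\mu=\sum_a\sqrt{\nu(a)}\;e_a\otimes\varphi_a .
\]
By Lemma \ref{lem:Phi}, the sets $\Phi^{-1}(a)$ are disjoint and have Lebesgue measure $\nu(a)$. Hence
\[
\mathcal Ue_a=\nu(a)^{-1/2}\,\mathbf 1_{\Phi^{-1}(a)}
\]
defines an isometry $\mathcal U$ from $\ell^2(\Omega_A)$ into $L^2([0,1]^n)=L^2([0,1])^{\otimes n}$. The vector $\Psi=(\mathcal U\otimes1)\sqrt\mu$ is the $\ell^2(\Omega_B)$-valued function
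\[
\Psi(u)=\varphi_{\Phi(u)},\qquad u\in[0,1]^n .
\]
The reduced state of $\Psi$ on $L^2([0,1]^n)$ is $\mathcal U\rho_A\mathcal U^*$, which has the same entropy as $\rho_A$. Let $\rho_k$ be the reduced state of $\Psi$ on the $k$-th copy of $L^2([0,1])$. By (E1),
\begin{equation}\label{sub}
S_{\sqrt\mu}(A)\le\sum_{k=1}^nS(\rho_k).
\end{equation}

\textbf{Step 2}. Fix $k$. We compute the diagonal of $\rho_k$ in the Fourier basis $f_m(s)=\e^{2\pi\mathrm ims}$, $m\in\Z$. Write $u_{-k}=(u_j)_{j\ne k}$, and let $\E$ denote integration with respect to Lebesgue measure. By the definition of the partial trace,
\[
q_m:=\langle f_m,\rho_kf_m\rangle=\E\bigg\|\int_0^1\overline{f_m(u_k)}\,\Psi(u)\,\d u_k\bigg\|^2 .
\]
The number $p=p_k(\Phi_1,\dots,\Phi_{k-1})$ depends only on $u_{-k}$. By \eqref{Phi}, the map $\Phi$ depends on $u_k$ only through $\Phi_k=\mathbf 1\{u_k>1-p\}$. So, for fixed $u_{-k}$, it takes a value $a^0$ for $u_k\le1-p$ and a value $a^1$ for $u_k>1-p$. We have $a^1\ge a^0$ by Lemma \ref{lem:Phi}, and
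\[
\Psi(u)=\varphi_{a^0}+\mathbf 1\{u_k>1-p\}\,(\varphi_{a^1}-\varphi_{a^0}).
\]
Put $D=\|\varphi_{a^1}-\varphi_{a^0}\|^2$. Using $(\sqrt s-\sqrt t)^2\le|s-t|$ and then \eqref{G}, we get
\begin{equation}\label{D}
D\le2\,\|\mu(\cdot\mid a^1)-\mu(\cdot\mid a^0)\|_\TV\le2\min\big\{1,\,G(a^1)-G(a^0)\big\}.
\end{equation}
For $m\ne0$, the $m$-th Fourier coefficient of $\mathbf 1_{(1-p,1]}$ has modulus $|\sin(\pi mp)|/(\pi|m|)$. By Parseval's identity, the squares of these moduli add up to $p(1-p)$. Therefore
\begin{equation}\label{qm}
q_m=\frac{\E[D\sin^2(\pi mp)]}{\pi^2m^2}\le\frac2{\pi^2m^2}\quad(m\ne0),\qquad w:=\sum_{m\ne0}q_m=\E\big[p(1-p)D\big].
\end{equation}
From (E2), \eqref{qm} and Lemma \ref{lem:entropy}, we obtain
\begin{equation}\label{Sk}
S(\rho_k)\le5\,\eta(w).
\end{equation}

\textbf{Step 3}. It remains to bound $w$. Given $u_{-k}$, the pair $(\Phi_k,G\circ\Phi)$ equals $(1,G(a^1))$ with probability $p$ and $(0,G(a^0))$ otherwise. Thus
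\[
\Cov(\Phi_k,G\circ\Phi\mid u_{-k})=p(1-p)\big(G(a^1)-G(a^0)\big).
\]
Together with \eqref{D}, \eqref{qm} and the law of total covariance, this gives
\[
\frac w2\le\E\big[\Cov(\Phi_k,G\circ\Phi\mid u_{-k})\big]
=\Cov_\nu(a_k,G(a))-\Cov\big(\E[\Phi_k\mid u_{-k}],\,\E[G\circ\Phi\mid u_{-k}]\big).
\]
The function $G$ is nondecreasing by \eqref{G}, and $\Phi$ is nondecreasing by Lemma \ref{lem:Phi}. Hence both conditional expectations are nondecreasing functions of $u_{-k}$, and the last covariance is nonnegative by (F3). We conclude that $w\le2\Cov_\nu(a_k,G(a))$. Now \eqref{Sk} and \eqref{eta} yield
\[
S(\rho_k)\le10\,\eta\big(\Cov_\nu(a_k,G(a))\big),
\]
and the proposition follows from \eqref{sub}.
\end{proof}

\section{Area law}\label{sec:area}

We begin with the covariance inequality.

\begin{proof}[Proof of Theorem \ref{th:cov}]
Let $\mu=\psi^2$, and assume first that $\mu$ is strictly positive. Its marginal $\nu$ on $\Omega_A$ is log-supermodular by (F1). Define
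\[
G(a)=\E_\mu\bigg[\sum_{y\in B}\sigma_y\,\bigg|\,\sigma_A=a\bigg].
\]
For $a\ge a'$, let $(b,b')$ be the ordered coupling in (F2). Then
\[
\|\mu(\cdot\mid a)-\mu(\cdot\mid a')\|_\TV\le\P\{b\ne b'\}\le\E\sum_{y\in B}(b_y-b'_y)=G(a)-G(a'),
\]
which is \eqref{G}. Moreover, $\Cov_\nu(a_x,G(a))=\sum_{y\in B}\Cov_\psi(\sigma_x,\sigma_y)$. So \eqref{eq:cov} follows from Proposition \ref{prop:key}.

In general, let $\mu_\epsilon$ be obtained from $\mu$ by flipping each spin independently with probability $\epsilon\in(0,\frac12)$. The transition kernel is log-supermodular as a function on $\Omega_V\times\Omega_V$, because $(1-\epsilon)^2\ge\epsilon^2$. By (F1), $\sqrt{\mu_\epsilon}$ is a strictly positive FKG state. It converges to $\psi$ as $\epsilon\downarrow0$, and both sides of \eqref{eq:cov} are continuous in the state.
\end{proof}

\begin{remark}\label{rem:sharp}
(1) For $0\le p\le\frac12$, the two-spin state $\sqrt{1-p}\,|00\rangle+\sqrt p\,|11\rangle$ is an FKG state with covariance $p(1-p)$. Its entanglement entropy is
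\begin{equation}\label{twospin}
p\log\frac1p+(1-p)\log\frac1{1-p}\ge p\log\frac1p+p(1-p)\ge\frac12\,\eta(p).
\end{equation}
For tensor products of such pairs, \eqref{eq:cov} therefore holds in the reverse direction with $\frac12$ in place of $10$.

(2) In the nonnegative state $\frac12(|000\rangle+|011\rangle+|101\rangle+|110\rangle)$, the spins are pairwise independent and each has entropy $\log2$. Tensor products of this state show that \eqref{FKG} cannot be dropped.

(3) Suppose that the spins take values in $\{0,\dots,q\}$ and that $\psi$ satisfies \eqref{FKG}. Replace $\sigma_x$ by the $q$ bits $\mathbf 1\{\sigma_x\ge i\}$, $1\le i\le q$, and extend $\psi$ by zero. The result is an FKG state with the same entanglement. It follows that \eqref{eq:cov} holds with $10q$ in place of $10$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:area}]
(i) By Theorem \ref{th:cov} and \eqref{eta},
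\[
S_\psi(A)\le10\sum_{z\ne0}\eta(\theta(z))\,\#\{x\in A:x+z\in B\}.
\]
Fix $z$ and a shortest lattice path $0=z_0,z_1,\dots,z_l=z$, where $l=|z|_1$. If $x\in A$ and $x+z\in B$, the translated path stays in the box $V$. Hence there is an $i$ with $x+z_{i-1}\in A$ and $x+z_i\in B$. These two sites form an edge of $\partial A$, and this edge together with $i$ determines $x$. So the cardinality above is at most $|z|_1|\partial A|$, which proves \eqref{eq:area}. When $\theta(z)=K|z|_1^{-a}$, the terms of the series are $O\big(|z|_1^{1-a}\log(2|z|_1)\big)$, and they are summable for $a>d+1$.

(ii) At most $2dL^{d-1}$ sites of $Q$ lie at $\ell^\infty$-distance exactly $r$ from $\Z^d\setminus Q$. Since all covariances are nonnegative, the inner sum in \eqref{eq:cov} is at most $u(r)$ at each such site. This gives \eqref{eq:cube}.

(iii) Let $L=2l$, $V=\{1-l,\dots,l\}^d$ and $Q=V+(l,0,\dots,0)$. For $1\le r\le l$ and each $x'\in\{1-l,\dots,l\}^{d-1}$, put the sites $(r,x')$ and $(1-r,x')$ in the state of Remark \ref{rem:sharp}(1), with $p=v(2r-1)$. Let $\psi$ be the tensor product of these pairs. The two sites of a pair are at distance $2r-1$ and $v$ is nonincreasing, so $u\le v$. By \eqref{twospin},
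\[
L^{1-d}S_\psi(V\cap Q)\ge\frac12\sum_{r=1}^l\eta(v(2r-1)).
\]
The right-hand side tends to infinity with $l$, again because $v$ is nonincreasing.
\end{proof}

\begin{remark}
Let $\psi$ be a random FKG state, such as the ground state of a disordered Hamiltonian \eqref{H}. By concavity of $\eta$, the bound \eqref{eq:area} holds for the mean of $S_\psi(A)$ as soon as the mean of $\Cov_\psi(\sigma_x,\sigma_y)$ is at most $\theta(y-x)$. This hypothesis tolerates rare regions that close the spectral gap.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:gap}]
We use the exponential clustering theorem \cite{HK06,NS06}. For a Hamiltonian with bounded finite-range interactions, a unique ground state and a gap at least $\Delta$, it gives
\[
|\langle n_xn_y\rangle_\infty-\langle n_x\rangle_\infty\langle n_y\rangle_\infty|\le C\e^{-c|x-y|_1},
\]
where $C,c>0$ depend only on $d,R,K$ and $\Delta$. The left-hand side equals $\Cov_{\psi_0}(\sigma_x,\sigma_y)$, and $\psi_0$ is an FKG state by Lemma \ref{lem:path}. Now apply Theorem \ref{th:area}(i).
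\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RFIM}]
The Hamiltonian is of the form \eqref{H}. In the variables $Z^t_x=2\sigma^t_x-1$, the measure $\P_N$ is a classical ferromagnetic Ising model on $V\times\Z/N\Z$. Its couplings are $\delta J_{xy}$ in space and $\frac12\log\coth(\delta h_x)$ in time, and its external fields are $\delta g_x$.

Ding, Song and Sun \cite[Corollary 1.3]{DSS23} proved that, in any finite ferromagnetic Ising model, the covariance of two spins in an arbitrary external field is at most their correlation in zero field. By Griffiths' inequality, the latter can only increase when we replace $J_{xy}$ by $1$ and $h_x$ by $h$. Letting $N\to\infty$ and then $\beta\to\infty$, we find that
\[
4\Cov_{\psi_0}(\sigma_x,\sigma_y)\le\langle Z_xZ_y\rangle^{\rm hom}_V,
\]
where the right-hand side is the ground state correlation of the homogeneous zero-field model in $V$. By Griffiths' inequality again, it is bounded by the corresponding correlation in infinite volume. For $h>h_c(d)$, that correlation is at most $C\e^{-c|x-y|_1}$ by the sharpness theorem of Bj\"ornberg and Grimmett \cite[Theorem 1.1]{BG09}. Theorem \ref{th:area}(i) completes the proof.
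\end{proof}

\section{Susceptibility}\label{sec:sus}

In this section $W$ is given by \eqref{pair}. We apply Proposition \ref{prop:key} with a different function $G$. It reflects the fact that, in the path integral, $A$ acts on $B$ only through the couplings that cross the boundary.

\begin{proof}[Proof of Theorem \ref{th:sus}]
\textbf{Step 1}. Let $\beta<\infty$ and work under the measure $\P_N$ of \eqref{path}. Denote by $\omega$ and $\xi$ the restrictions of the path to $A$ and to $B$, and set
\[
a=(\omega^0,\omega^{N/2}),\qquad b=(\xi^0,\xi^{N/2}).
\]
The pair $(a,b)$ has law $\mu_N$. The laws of $\omega$ and of $a$ are log-supermodular by (F1). Define
\[
\Gamma(\omega)=\delta\sum_t\sum_{y\in A}J_A(y)\,\omega^t_y,\qquad G(a)=\E_N[\Gamma(\omega)\mid a].
\]
We claim that \eqref{G} holds for $\mu_N$ and this $G$.

By \eqref{path} and \eqref{pair}, there is a weight $\pi(\xi)$, not depending on $\omega$, such that
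\[
\P_N(\xi\mid\omega)\ \propto\ \pi(\xi)\,\e^{F(\omega,\xi)},\qquad F(\omega,\xi)=\delta\sum_t\sum_{y\in A}\sum_{z\in B}J_{yz}\,\omega^t_y\,\xi^t_z .
\]
Let $\omega\ge\omega'$ and $\gamma=\Gamma(\omega)-\Gamma(\omega')$. Then $0\le F(\omega,\xi)-F(\omega',\xi)\le\gamma$ for all $\xi$. This implies $\P_N(\xi\mid\omega)\ge\e^{-\gamma}\P_N(\xi\mid\omega')$ for all $\xi$, and hence
\begin{equation}\label{TVomega}
\|\P_N(\xi\in\cdot\mid\omega)-\P_N(\xi\in\cdot\mid\omega')\|_\TV\le1-\e^{-\gamma}\le\Gamma(\omega)-\Gamma(\omega').
\end{equation}
Now let $a\ge a'$. Applying (F2) to the law of $\omega$, we can couple its conditional laws given $a$ and given $a'$ so that $\omega\ge\omega'$. Since $a$ is a function of $\omega$,
\[
\mu_N(\cdot\mid a)=\E_N\big[\P_N(b\in\cdot\mid\omega)\,\big|\,a\big].
\]
By convexity of the total variation norm and \eqref{TVomega},
\[
\|\mu_N(\cdot\mid a)-\mu_N(\cdot\mid a')\|_\TV\le\E[\Gamma(\omega)-\Gamma(\omega')]=G(a)-G(a'),
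\]
as claimed.

\smallskip
\textbf{Step 2}. We identify the covariances. Differentiating \eqref{path} in $g_y$ gives
\[
\chi^{(N)}(x,y):=\frac{\partial}{\partial g_y}\frac{\tr(n_xT^N)}{\tr T^N}=\delta\sum_t\Cov_{\P_N}(\sigma^0_x,\sigma^t_y).
\]
This kernel is nonnegative by (F2). It is symmetric because $\P_N$ is invariant under time shifts. For the same reason, for $x\in A$ and $s\in\{0,N/2\}$,
\[
\Cov_{\P_N}(\omega^s_x,G(a))=\Cov_{\P_N}(\omega^s_x,\Gamma(\omega))=\sum_{y\in A}\chi^{(N)}(x,y)J_A(y).
\]
Proposition \ref{prop:key}, applied on two copies of $V$, shows that the entanglement entropy of the two copies of $A$ in $\sqrt{\mu_N}$ is at most
\[
20\sum_{x\in A}\eta\bigg(\sum_{y\in A}\chi^{(N)}(x,y)J_A(y)\bigg).
\]

\textbf{Step 3}. We pass to the limit. The functions $\tr(n_xT^N)$ and $\tr T^N$ are entire in $g$. As $N\to\infty$, they converge locally uniformly to $\tr(n_x\e^{-\beta H})$ and $\tr\e^{-\beta H}$. Hence $\chi^{(N)}\to\chi_\beta$, and in particular $\chi_\beta$ is nonnegative and symmetric. In view of \eqref{limits}, this proves \eqref{eq:sus} for $\beta<\infty$.

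Let $E_0<E_1\le\cdots$ be the eigenvalues of $H$, with real orthonormal eigenvectors $\phi_0=\psi_0,\phi_1,\dots$. Duhamel's formula reads
\[
\chi_\beta(x,y)=\int_0^\beta\frac{\tr\big(\e^{-(\beta-t)H}n_x\e^{-tH}n_y\big)}{\tr\e^{-\beta H}}\,\d t-\beta\langle n_x\rangle_\beta\langle n_y\rangle_\beta .
\]
Expanding in eigenvectors and using $E_1>E_0$, we obtain
\begin{equation}\label{chiinf}
\lim_{\beta\to\infty}\chi_\beta(x,y)=2\sum_{k\ge1}\frac{\langle\phi_0,n_x\phi_k\rangle\langle\phi_k,n_y\phi_0\rangle}{E_k-E_0}=\chi_\infty(x,y),
\end{equation}
where the last equality is first-order perturbation theory for $\psi_0$. Finally, $R_\beta(A)\to2S_{\psi_0}(A)$ by \eqref{limits}. So \eqref{eq:sus} holds for $\beta=\infty$ as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sus}]
Let $s=\sum_{x,y\in A}\chi_\beta(x,y)J_A(y)$. By Theorem \ref{th:sus} and Jensen's inequality,
\begin{equation}\label{Jensen}
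R_\beta(A)\le20\,\Lambda_A(s).
\end{equation}
The function $\Lambda_A$ is concave and nondecreasing.

(i) Since $\chi_\beta\ge0$, we have $s\le\bar\chi\,J(\partial A)$. Now use \eqref{Jensen}.

(ii) Let $\mathcal N=\sum_xn_x$. By transitivity, $\sum_x\chi_\infty(x,y)$ does not depend on $y$. By \eqref{chiinf}, it equals
\[
\frac2{|V|}\sum_{k\ge1}\frac{\langle\phi_k,\mathcal N\phi_0\rangle^2}{E_k-E_0}
\le\frac2{|V|\Delta^2}\sum_{k\ge1}(E_k-E_0)\langle\phi_k,\mathcal N\phi_0\rangle^2
=\frac{\langle\phi_0,[\mathcal N,[H,\mathcal N]]\phi_0\rangle}{|V|\Delta^2}.
\]
A direct computation gives $[\mathcal N,[H,\mathcal N]]=h\sum_xX_x$. Thus (i) applies with $\beta=\infty$ and $\bar\chi=h/\Delta^2$.

(iii) Write $s(\lambda)$ and $\langle\cdot\rangle_{\beta,\lambda}$ for the quantities attached to $H-\lambda\sum_xn_x$. Because $\chi_\beta$ is nonnegative and symmetric,
\[
s(\lambda)\le\sum_{y\in A}J_A(y)\sum_{x\in V}\chi_\beta(y,x)=\sum_{y\in A}J_A(y)\,\frac{\d}{\d\lambda}\langle n_y\rangle_{\beta,\lambda}.
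\]
As $0\le n_y\le1$, it follows that $\int_Is(\lambda)\,\d\lambda\le J(\partial A)$. We integrate \eqref{Jensen} over $I$ and apply Jensen's inequality once more.
\end{proof}

\appendix
\section{Appendix}

This appendix proves the estimate used in \eqref{Sk}.

\begin{lemma}\label{lem:entropy}
Let $(q_m)_{m\in\Z}$ be a probability vector with $q_m\le2/(\pi^2m^2)$ for all $m\ne0$, and let $w=1-q_0$. Then
\[
-\sum_{m\in\Z}q_m\log q_m\le5\,\eta(w).
\]
\end{lemma}
\begin{proof}
We may assume $w>0$. First, $-q_0\log q_0\le1-q_0=w$. For $m\ne0$ put $r_m=w/(4m^2)$, so that $\sum_{m\ne0}r_m=\pi^2w/12\le w$. Summing the inequality $-q_m\log q_m\le-q_m\log r_m+r_m-q_m$, we get
\[
-\sum_{m\ne0}q_m\log q_m\le w\log\frac4w+2\sum_{m\ne0}q_m\log|m| .
\]
For $t\ge1$ we have $\sum_{|m|>t}q_m\le4/(\pi^2\lfloor t\rfloor)\le1/t$, and this sum is also at most $w$. Therefore
\[
\sum_{m\ne0}q_m\log|m|=\int_1^\infty\sum_{|m|>t}q_m\,\frac{\d t}t\le\int_1^\infty\min\Big\{w,\frac1t\Big\}\frac{\d t}t=w\log\frac1w+w .
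\]
Altogether, the entropy is at most $(3+\log4)\,w+3w\log(1/w)\le5\,\eta(w)$.
\end{proof}

\end{document}
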